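\documentclass[11pt]{amsart}
\usepackage{amssymb,mathrsfs}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lem}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}
\newcommand{\dA}{\mathbb A}\newcommand{\dC}{\mathbb C}\newcommand{\dL}{\mathbb L}
\newcommand{\dQ}{\mathbb Q}\newcommand{\dR}{\mathbb R}\newcommand{\dZ}{\mathbb Z}
\newcommand{\cG}{\mathcal G}\newcommand{\cL}{\mathcal L}\newcommand{\sL}{\mathscr L}
\newcommand{\tP}{\mathtt P}\newcommand{\rH}{\mathrm H}\newcommand{\fm}{\mathfrak m}
\newcommand{\half}{\tfrac12}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\As}{As}\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\diag}{diag}\DeclareMathOperator{\vol}{vol}\DeclareMathOperator{\Nm}{Nm}

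\begin{document}

\title{Full $p$-adic $L$-functions for Rankin--Selberg products over CM fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend Y.~Liu's anticyclotomic $p$-adic $L$-function for $\GL_n\times\GL_{n+1}$ to a bounded measure on the whole ray class group. The period is unchanged, both root numbers are allowed, and neither representation has to be cuspidal. This proves a hypothesis of his paper. We also split such measures along isobaric summands. This yields $p$-adic $L$-functions for $\GL_N\times\GL_{N'}$ in arbitrary ranks, for tempered ordinary pairs of regular weight.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The study of $p$-adic $L$-functions for $\GL_n\times\GL_{n+1}$ by modular symbols goes back to Kazhdan--Mazur--Schmidt \cite{KMS}, and was developed by Januszewski \cite{Jan16,Jan24} and D.~Liu--Sun \cite{LS}. It requires a cusp form on the larger group. Over a CM extension $E/F$, Y.~Liu \cite[Theorem~5.2]{Liu} used definite unitary groups instead. His construction applies to conjugate self-dual \emph{isobaric} representations $\Pi=\Pi_n\boxtimes\Pi_{n+1}$ of minimal weight and root number $+1$, and has the explicit period
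\begin{equation}\label{eq:omega}
\Omega(\Pi)=2^{d(\Pi_n)+d(\Pi_{n+1})}\,\Delta_{n+1}^{-1}\,L(1,\Pi_n,\As^{(-1)^n})L(1,\Pi_{n+1},\As^{(-1)^{n+1}}),
\end{equation}
where $d(\Pi_N)$ counts the cuspidal summands and $\Delta_{n+1}=\prod_{i=1}^{n+1}L(i,\eta_{E/F}^i)$. It sees only anticyclotomic twists, as do its extensions to other weights \cite{LS} and to finite slope \cite{Dim}. That a measure with this period exists in all directions is \cite[Hypothesis~7.14]{Liu}. For cuspidal $\Pi$, this was known up to an unspecified complex constant \cite{Jan16}, and in the cyclotomic direction under local conditions, by Disegni--Zhang \cite[Theorem~B]{DZ}.

Our first result, Theorem~\ref{th:main}, proves the hypothesis in general. Let $\Pi$ be as in \cite{Liu}, with coefficients in a $p$-adic field $\dL$ and with either root number. Let $\tP$ be a set of $p$-adic places of $F$, split in $E$ or not, above which $\Pi$ is semi-stably ordinary, with characters $\nu_i,\nu'_j$. We construct a bounded $\dL$-valued measure $\sL_\tP(\Pi)$ on the ray class group $\cG_\tP$ of conductor $\tP^\infty$ such that
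\[
\sL_\tP(\Pi)(\Xi)=\prod_{u\mid\tP}\prod_{i+j\leq n+1}\gamma(\half,\nu_i\nu'_j\Xi_u)^{-1}\cdot
\frac{L^\tP(\half,(\Pi_n\otimes\Xi)\times\Pi_{n+1})}{\Omega(\Pi)}
\]
for every finite character $\Xi$ of $\cG_\tP$, under every complex embedding of the coefficients. Up to an elementary constant, its anticyclotomic part is the measure of \cite[Theorem~5.2]{Liu}. If the latter is nonzero, it is a product of $d(\Pi_n)d(\Pi_{n+1})$ bounded measures, one for each pair of cuspidal summands (Corollary~\ref{co:factor}).

Our second result, Theorem~\ref{th:ranks}, removes the conditions on the ranks and on the relative position of the weights. Let $\Pi,\Pi'$ be tempered algebraic representations of $\GL_N,\GL_{N'}$ over $E$, with $N,N'$ arbitrary and $s=\half$ critical. Suppose that they have regular weight, are ordinary above $p$, and satisfy the Panchishkin condition. Then one bounded measure interpolates the central values of all twists of $\Pi\times\Pi'$ by unitary algebraic Hecke characters of $p$-power conductor that preserve the relative position of the weights, with the factors at $p$ predicted by Coates and Perrin-Riou \cite{Coa}. (Slightly more regularity is needed if $N,N'$ are both even and two $p$-adic places of $F$ are nonsplit.) Besides the works on consecutive ranks, the closest result is that of D.~Liu \cite{DLiu}, for equal ranks and balanced weights.

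The proofs have three steps. First, an element of the Bernstein center of $\GL_n$ at an auxiliary place makes an Eisenstein class on $\GL_{n+1}$ vanish along the part of the boundary that the modular symbol meets. This is modelled on the treatment of Eisenstein symbols for $\GL_2$ \cite{Ste} and on the operators of Lindenstrauss--Venkatesh \cite{LV}. At $p$ we use the open orbit integrals of \cite{LLSS} as in \cite{LS}, and the congruence argument of \cite{Jan24}. Second, we identify the period by a cohomological reading of the Flicker--Rallis period, as in \cite{GHL}, using its spectral expansion \cite{BPCZ}; an archimedean constant is fixed by a global example, as in \cite{GL}. Third, we enlarge an arbitrary pair to one of consecutive ranks by adding auxiliary summands, a device used for algebraicity in \cite{Mah,GH}. Lemma~\ref{le:division}, which rests on Hilbert's Theorem~90, removes the auxiliary factors without creating poles.

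We do not reach all weights in arbitrary ranks: regularity is what makes the auxiliary factors nonzero. In Theorem~\ref{th:ranks} the periods are not identified, and noncentral values are not treated. The nonvanishing conjecture \cite[Conjecture~5.6]{Liu} is not proved here.

\subsection*{Notation and conventions}
\begin{itemize}
\item Put $d=[F:\dQ]$, $\dA=\dA_E$ and $\eta=\eta_{E/F}$. A subscript $f$ denotes the finite part. Global $L$-functions have no archimedean factors, and a superscript omits Euler factors.
\item We identify $\dC_p$ with $\dC$ by a fixed isomorphism. Each embedding $\tau\colon E\to\dC$ then induces a $p$-adic place $u$, and we write $\tau\mid u$.
\item $\tP$ is a set of $p$-adic places of $F$, and $E_\tP=\prod_{u\mid\tP}E_u$. The group $\cG_\tP$ is the Galois group of the maximal abelian extension of $E$ unramified outside $\tP$, viewed as a quotient of $E^\times\backslash\dA^\times$.
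\item We fix a nontrivial character $\psi$ of $E\backslash\dA$. Haar measures at finite places are rational. Tate's factors are formed with $\psi_u$ and the measure giving $O_{E_u}$ volume $1$.
\item A Hecke character $\chi$ has \emph{type} $k=(k_\tau)$, with $k_\tau\in\dZ$, if $\chi_\infty=\prod_\tau\tau^{k_\tau}$. Its $p$-adic avatar is $\widehat\chi(x)=\chi(x_f)\prod_\tau\tau(x_p)^{k_\tau}$. Every $k$ with $k_\tau+k_{\bar\tau}$ constant is the type of a character unramified outside $p$, since $\prod_\tau\tau^{k_\tau}$ kills the units congruent to $1$ modulo $p^2$.
\item $G=\GL_n\times\GL_{n+1}$ contains $H=\GL_n$ via $h\mapsto(h,\diag(h,1))$.
\end{itemize}

\section{Rankin--Selberg pairs}

\begin{definition}
A \emph{tempered algebraic representation} of rank $N$ is an isobaric sum $\Pi$ on $\GL_N(\dA)$ of unitary cuspidal representations, tempered at all places, whose component at the place of each $\tau$ is induced from characters
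\[
z\mapsto(\tau z/|\tau z|)^{2a_{\tau,i}},\qquad a_{\tau,1}>\dots>a_{\tau,N}.
\]
The \emph{exponents} $a_{\tau,i}$ are required to lie all in $\dZ$ or all in $\half+\dZ$. We say that $\Pi$ has \emph{regular weight} if $a_{\tau,i}-a_{\tau,i+1}\geq2$ for all $\tau,i$.

A \emph{pair} $(\Pi,\Pi')$ consists of two such representations whose exponents satisfy $a_{\tau,i}+a'_{\tau,j}\in\half+\dZ$. Put
\[
J_\tau=\{(i,j)\mid a_{\tau,i}+a'_{\tau,j}>0\}.
\]
The pair is \emph{interlacing} if its ranks are $(n,n+1)$ and $J_\tau=\{(i,j)\mid i+j\leq n+1\}$ for all $\tau$.
\end{definition}

Note that $a_{\bar\tau,i}=-a_{\tau,N+1-i}$. The summands of $\Pi$ are pairwise non-isomorphic. Thus $\Pi$ is an irreducible induced representation, realized by Eisenstein series with nonzero Whittaker coefficient \cite{Sha}. Temperedness at finite places is automatic for conjugate self-dual summands \cite[Theorem~1.2]{Car}. The \emph{relevant} representations of \cite[Definition~2.1]{Liu} are those with conjugate self-dual summands and exponents $\rho_i=\frac{N+1}2-i$. Two of them of ranks $n,n+1$ form an interlacing pair.

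Let $(\Pi_n,\Pi_{n+1})$ be an interlacing pair. For $W$ in the Whittaker model of $\Pi_{n,v}\boxtimes\Pi_{n+1,v}$ with respect to $(\psi_v^{-1},\psi_v)$, put
\[
Z_v(W,\chi)=\int_{U_n(E_v)\backslash H(E_v)}W(h)\chi_v(\det h)\,dh,
\]
where $U_n$ is the upper triangular unipotent group. This converges if $|\chi_v|=|\cdot|^s$ with $s\geq0$. For finite $v$, some $W$ satisfies $Z_v(W,\chi)=L(\half,(\Pi_{n,v}\otimes\chi_v)\times\Pi_{n+1,v})$ for all unramified $\chi_v$ \cite{JPSS}.

A finite place $w\nmid p$ of $E$ is \emph{auxiliary} if $\Pi_n$, $\Pi_{n+1}$ and $\psi$ are unramified there. A maximal parabolic subgroup of $\GL_{n+1}(E_w)$ is \emph{special} if the subspace it stabilizes is contained in $E_w^n$ or contains $e_{n+1}$. This notion is stable under conjugation by $H(E_w)$. A vector of $\Pi_{n+1,w}$ is \emph{$H$-cuspidal} if its image in the Jacquet module of every special parabolic subgroup is zero.

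\begin{lem}\label{le:smooth}
Let $w$ be auxiliary, with uniformizer $\varpi_w$ and residue cardinality $q$. There is a vector $W_w=W_n\otimes W_{n+1}$ with $W_{n+1}$ $H$-cuspidal such that, for unramified $\chi_w$,
\[
Z_w(W_w,\chi)=D_w(\chi)\,L(\half,(\Pi_{n,w}\otimes\chi_w)\times\Pi_{n+1,w}).
\]
Here $D_w(\chi)$ is a nonzero polynomial in $\chi(\varpi_w)^{-1}$ whose roots have complex absolute value $q^{\pm1/2}$.
\end{lem}

\begin{proof}
Let $\beta_1,\dots,\beta_{n+1}$ be the Satake parameters of $\Pi_{n+1,w}$. The Iwahori component of the Bernstein center of $H(E_w)$ is $\dC[X_1^{\pm1},\dots,X_n^{\pm1}]^{S_n}$. Consider its element
\[
\zeta=\prod_{i,j}(X_i-q^{1/2}\beta_j)(X_i-q^{-1/2}\beta_j).
\]
Let $Q$ be special. Then $Q\cap H$ is parabolic in $H$, and its unipotent radical lies in that of $Q$. On Levi quotients the inclusion is $\GL_k\times\GL_{n-k}\subseteq\GL_k\times\GL_{n+1-k}$, for some $1\leq k\leq n$. On $\GL_k$, the characters $\delta_Q^{1/2}$ and $\delta_{Q\cap H}^{1/2}$ differ by $|\det|^{\pm1/2}$.

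Frobenius reciprocity gives an $H(E_w)$-map from $\Pi_{n+1,w}$ to the induction from $Q\cap H$ of its Jacquet module along $Q$. The target has a finite filtration whose graded pieces are normalized inductions of $\pi|\det|^{\pm1/2}\boxtimes\pi'$. Here $\pi$ is irreducible with cuspidal support among the $\beta_j$, and $\pi'$ is a smooth representation of $\GL_{n-k}$. The Bernstein center is compatible with parabolic induction, so $\zeta$ kills each piece.

There are finitely many $Q$ up to $H(E_w)$-conjugacy. Hence $W_{n+1}=\zeta^MW_{n+1}^\circ$ is $H$-cuspidal for large $M$, where $W_{n+1}^\circ$ is spherical. Take $W_n$ spherical. The zeta integral defines an $H(E_w)$-map $\Pi_{n+1,w}\to(\Pi_{n,w}\otimes\chi_w)^\vee$. On the target, $\zeta$ acts by the substitution $X_i=(\alpha_i\chi(\varpi_w))^{-1}$, where the $\alpha_i$ are the Satake parameters of $\Pi_{n,w}$. As $|\alpha_i|=|\beta_j|=1$, the lemma follows.
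\end{proof}

\section{$p$-adic measure}

Let $\cG=\Delta\times\Gamma$, with $\Delta$ finite abelian and $\Gamma\simeq\dZ_p^r$, and let $\cG^*$ be its group of finite characters. Functions on $\cG^*$ correspond to $\dC_p$-valued distributions on $\cG$. Denote by $\Lambda(\cG)$ the ring of bounded distributions, which we call \emph{measures}. It is a product of copies of $\Lambda(\Gamma)$, one for each coset of $\Gamma^*$. The ring $\Lambda(\Gamma)$ consists of the power series in $r$ variables with bounded coefficients. Its supremum norm is multiplicative, being a limit of Gauss norms.

For a function $f$ on $\cG^*$ and $\theta\in\cG^*$, put $f^\theta(\Xi)=f(\theta\Xi)$. We call $f$ an \emph{algebraic measure} if $f\in\Lambda(\cG)$ and the ratios of its nonzero values lie in $\overline\dQ$. We call $f$ \emph{generically nonzero} if there is a non-zero-divisor $\mu\in\Lambda(\cG)$ such that $\mu(\Xi)\neq0$ implies $f(\Xi)\neq0$. The latter property passes to products, factors and translates.

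\begin{lem}\label{le:division}
Let $f,A$ be functions on $\cG^*$, with $A$ generically nonzero. If $f^\theta A$ is an algebraic measure for every $\theta\in\cG^*$, then so is $f$.
\end{lem}

\begin{proof}
Boundedness can be checked on each coset of $\Gamma^*$ on which $f$ is not identically zero. Translating $f$ and $A$, we may therefore assume that $\cG=\Gamma$ and $f(1)A(1)\neq0$. Put $P_\theta=f^\theta A$. A finite subgroup $\Theta\subseteq\Gamma^*$ acts faithfully by translation on the fraction field of $\Lambda(\Gamma)$. The pointwise identity
\[
P_{\theta\theta'}\cdot(P_1)^\theta=P_\theta\cdot(P_{\theta'})^\theta
\]
says that $\theta\mapsto P_\theta/P_1$ is a cocycle. By Hilbert's Theorem~90, it equals $g^\theta/g$ for some $g\neq0$. Multiplying by the $\Theta$-norm of a denominator, we may take $g\in\Lambda(\Gamma)$.

Let $x$ be a coset of $\bigcap_{\theta\in\Theta}\ker\theta$, and put $Q_x=|\Theta|^{-1}\sum_{\theta\in\Theta}\theta(x)^{-1}P_\theta$. Then $Q_x\cdot g=P_1\cdot(g|_x)$, where $g|_x$ is the restriction of the measure $g$ to $x$. Since $\|g|_x\|\leq\|g\|$ and the norm is multiplicative, we get $\|Q_x\|\leq\|P_1\|$. Now $Q_x(1)/A(1)$ is the mass that the distribution $f$ gives to $x$. It is bounded by $\|P_1\|/|A(1)|_p$, independently of $\Theta$ and $x$.

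We return to general $\cG$ and suppose that $f(\Xi)$ and $f(\theta\Xi)$ are nonzero. Let $\Theta$ be generated by $\theta$. As $\prod_{\theta'\in\Theta}A^{\theta'}$ is generically nonzero, $A$ has no zero on some coset of $\Theta$. For $\xi$ in this coset, compare the values of $f^{\Xi/\xi}A$ at $\theta\xi$ and $\xi$:
\[
\frac{f(\theta\Xi)}{f(\Xi)}\cdot\frac{A(\theta\xi)}{A(\xi)}\in\overline\dQ.
\]
The product over all such $\xi$ is $(f(\theta\Xi)/f(\Xi))^{|\Theta|}$. So the ratio is algebraic.
\end{proof}

\begin{lem}\label{le:four}
Let $f,A,B,C$ be functions on $\cG^*$, with $A,B,C$ generically nonzero. If $f^{\theta\theta'}A^\theta B^{\theta'}C$ is an algebraic measure for all $\theta,\theta'$, then so is $f$.
\end{lem}

\begin{proof}
For each $\theta'$, apply Lemma~\ref{le:division} to $f^{\theta'}A$ and $B^{\theta'}C$. Then apply it to $f$ and $A$.
\end{proof}

\begin{lem}\label{le:euler}
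If $f$ is a function on $\cG_\tP^*$ such that $D_wf$ is a measure for every auxiliary $w$, then $f$ is a measure.
\end{lem}

\begin{proof}
Write $\cG_\tP=\Delta\times\Gamma$. Each $D_w$ is a measure with no zero on $\cG_\tP^*$. It is a unit if the Frobenius of $w$ has finite order, which settles the case $r=0$. The part of $\cG_\tP/\Delta$ inverted by complex conjugation has rank $\sum_{v\in\tP}[F_v:\dQ_p]$. So if $r=1$, every $w$ inert over $F$ has Frobenius of finite order.

If $r\geq2$, choose $w,w'$ whose Frobenius elements project to part of a basis of $\Gamma$. On each coset of $\Gamma^*$, the measures $D_w$ and $D_{w'}$ are then nonzero polynomials in different variables $T_1$ and $T_2$, and
\[
D_{w'}\cdot(D_wf)=D_w\cdot(D_{w'}f).
\]
A linear factor $T_1-c$ of $D_w$ is a unit if $|c|_p\geq1$. If $|c|_p<1$, the identity shows that $D_wf$ vanishes at $T_1=c$, so it is divisible by $T_1-c$ in $\Lambda(\Gamma)$. Cancelling the factors one by one proves the lemma.
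\end{proof}

\section{Ordinary condition}

\begin{definition}\label{de:ordinary}
A tempered algebraic representation $\Pi$ is \emph{ordinary} at $u\mid p$ if $\Pi_u$ is a subquotient of the normalized induction of smooth characters $\nu_1,\dots,\nu_N$ of $E_u^\times$ with
\[
|\nu_i(x)|_p=\prod_{\tau\mid u}|\tau(x)|_p^{-a_{\tau,i}}.
\]
A pair $(\Pi,\Pi')$ is \emph{$\tP$-ordinary} if, for every $u\mid\tP$, both members are ordinary at $u$ and $J_\tau$ is the same set $J_u$ for all $\tau\mid u$ (the Panchishkin condition). We then put
\begin{equation}\label{eq:L}
\cL(\Pi,\Pi')(\chi)=\prod_{u\mid\tP}\prod_{(i,j)\in J_u}\gamma(\half,\nu_i\nu'_j\chi_u)^{-1}\cdot L^\tP(\half,(\Pi\otimes\chi)\times\Pi').
\end{equation}
\end{definition}

Representations of rank one are always ordinary. For relevant representations and split places we recover \cite[Definition~4.2]{Liu}, with $\mu_i=\nu_i|\cdot|^{(1-N)/2}$. For $\chi\in\cG_\tP^*$ and $(i,j)\in J_u$, the character $\nu_i\nu'_j\chi_u|\cdot|^{1/2}$ is nontrivial, as one sees from its $p$-adic absolute value. So every factor in \eqref{eq:L} is finite, and $\cL(\Pi,\Pi')$ is a function on $\cG_\tP^*$. It is symmetric in $\Pi,\Pi'$ and multiplicative in isobaric sums, and twisting $\Pi$ by $\theta\in\cG_\tP^*$ translates it by $\theta$.

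Now let $(\Pi_n,\Pi_{n+1})$ be interlacing and $\tP$-ordinary. In the rest of this section, groups stand for their $E_\tP$-points. Let $B^-$ and $U$ be the lower triangular Borel subgroup and the upper triangular unipotent subgroup of $G$. Let $I$ be the normalized induction of $(\nu,\nu')$ from $B^-$. By their $p$-adic absolute values, the $\nu_i$ are distinct and $\nu_i\neq\nu_j|\cdot|$ for $i>j$; the same holds for $\nu'$. Hence the generic constituent of $I$ is a quotient \cite{Zel}. The Jacquet integral $f\mapsto W_f$ thus maps $I$ onto the Whittaker model of $\Pi_{n,\tP}\boxtimes\Pi_{n+1,\tP}$.

By \cite[Lemma~1.1 and Theorem~1.6]{LLSS}, there is $z\in G(\dZ)$ such that $B^-\times H\to B^-zH$ is a bijection onto a Zariski open subset of $G$, and for $f$ supported in this subset,
\begin{equation}\label{eq:llss}
Z_\tP(W_f,\chi)=c_\tP\,\chi_\tP(-1)^m\prod_{u\mid\tP}\prod_{i+j\leq n+1}\gamma(\half,\nu_i\nu'_j\chi_u)^{-1}\int_Hf(zh)\chi(\det h)\,dh.
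\end{equation}
Here $c_\tP\neq0$ is independent of $f$ and $\chi$, and $m$ depends only on $n$. The identity is proved there in a range of convergence that includes unitary $\nu,\nu',\chi$. It extends to our case by continuation in unramified twists, keeping the compactly supported function $h\mapsto f(zh)$ fixed.

Let $K_0=B_0^-U_0$ be a principal congruence subgroup of $G$ on whose diagonal part $(\nu,\nu')$ is trivial. Let $f_0\in I^{K_0}$ have support $B^-U_0$ and value $1$ at the identity. Let $t\in G$ have the component $\diag(p^{N-1},\dots,p,1)$ in $\GL_N$, for $N=n,n+1$. Put
\[
\alpha=\bigl((\nu,\nu')\delta_{B^-}^{1/2}\bigr)(t),\qquad g_c=z^{-1}t^c,\qquad H_c=H\cap g_cK_0g_c^{-1}.
\]

\begin{lem}\label{le:cell}
For large $c$, the section $f_c=\alpha^{-c}g_cf_0$ is supported in $B^-zH$, and $h\mapsto f_c(zh)$ is the characteristic function of $H_c$. The groups $H_c$ shrink to the identity.
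\end{lem}

\begin{proof}
Put $K_c=t^cK_0t^{-c}$ and $U_c=t^cU_0t^{-c}$. The section $\alpha^{-c}t^cf_0$ is $K_c$-invariant, has value $1$ at the identity, and has support $B^-K_c=B^-U_c$. The $U_c$ shrink to the identity, so $U_c\subseteq B_0^-zHz^{-1}$ for large $c$. Since $B_0^-\subseteq K_c$, this gives $B^-U_c=B^-zH_cz^{-1}$. Both assertions follow, because $h\mapsto B^-zh$ is an open embedding.
\end{proof}

\section{Eisenstein cohomology}

Let $\Pi$ be tempered algebraic of rank $N$, with $a_{\tau,i}-\rho_i\in\dZ$. Let $V$ be the algebraic representation of $\prod_\tau\GL_N(\dC)$ with lowest weight $(\rho_i-a_{\tau,i})$. Put $b_N=dN(N-1)/2$ and $K_\infty=\dR_{>0}\mathrm U(N)^d$. For a neat open compact subgroup $K=\prod_vK_v$ of $\GL_N(\dA_f)$, put
\[
X=\GL_N(E)\backslash\GL_N(\dA)/K_\infty K.
\]
The $(\mathfrak g,K_\infty)$-cohomology of $\Pi_\infty\otimes V$ vanishes below degree $b_N$ and is a line in degree $b_N$ \cite[III.3.3]{BW}. We fix a generator in the Whittaker model of $\Pi_\infty$, depending only on the exponents. Each $W$ in the Whittaker model of $\Pi_f^K$ then gives a closed $V$-valued form $\omega_W$ on $X$, with class $[W]$. A subscript $\fm$ denotes the generalized eigenspace for the Hecke eigenvalues of $\Pi$ outside a large finite set of places. Let $\overline X$ be the Borel--Serre compactification, and $\partial_QX$ the union of its open faces of type $Q$.

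\begin{lem}\label{le:bottom}
\begin{enumerate}
\item The map $W\mapsto[W]$ is an isomorphism $\Pi_f^K\simeq\rH^{b_N}(X,V)_\fm$.
\item For every proper parabolic subgroup $Q$ and $i<b_N$, we have $\rH^i(\partial_QX,V)_\fm=0$.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), cohomology is computed by automorphic forms \cite[Theorem~18]{Fra}, and the Hecke eigenvalues determine the cuspidal support \cite{JS}. By \cite[Theorem~1.4]{FS}, the corresponding space $\mathcal A$ is spanned by the Taylor coefficients at $\lambda=0$ of the Eisenstein series $E(f,\lambda)$, $f\in\Pi$. These series are holomorphic there. As the summands of $\Pi$ are distinct, the constant term shows that $\mathcal A$ is isomorphic to the module of jets at $0$ of the induced representations. In particular, all its irreducible subquotients are isomorphic to $\Pi$. On modules with this property $\rH^{b_N-1}$ vanishes, so $\rH^{b_N}$ is left exact.

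Let $z_1,\dots,z_l$ generate the annihilator of $\Pi_\infty$ in the center of the enveloping algebra. The infinitesimal character is regular, so the Harish-Chandra map is \'etale at it. Hence the kernel of $(z_i)\colon\mathcal A\to\mathcal A^l$ consists of the jets of order zero, which form $\Pi$. The $z_i$ act by zero on cohomology by Wigner's lemma, and (1) follows.

For (2), let $M=\prod_k\GL_{N_k}$ be the Levi quotient of $Q$. Then $\rH^i(\partial_QX,V)$ is a sum, over Kostant representatives $y=(y_\tau)$, of modules induced from $\rH^{i-\ell(y)}(X_M,V_y)$ \cite[Chapter~4]{HR}. Apply \cite{Fra,JS} to $M$. Up to the twist by $\delta_Q^{1/2}$, the representations that contribute to $\fm$ arise by distributing the summands of $\Pi$ among the blocks. Their cohomology starts in degree $\sum_kb_{N_k}$. The infinitesimal character forces $y_\tau$ to be the shuffle that merges the exponents of the blocks at $\tau$. The order of the exponents is reversed at $\bar\tau$, so $\ell(y_\tau)+\ell(y_{\bar\tau})=\sum_{k<l}N_kN_l$. Thus $i\geq\sum_kb_{N_k}+d\sum_{k<l}N_kN_l=b_N$.
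\end{proof}

Now let $N=n+1$ and fix an auxiliary place $w$. Open faces of $\overline X$ are indexed by classes of pairs $(Q,g)$, with $Q$ a rational parabolic subgroup and $g\in\GL_N(\dA_f)$. Call a face \emph{good} if, for every maximal $Q'\supseteq Q$, the group $g_w^{-1}Q'(E_w)g_w$ is $K_w$-conjugate to a special one. Let $\partial$ be the union of the good faces. Then $X^+=X\cup\partial$ is open in $\overline X$, and it is preserved by Hecke correspondences away from $w$.

\begin{proposition}\label{pr:lift}
Suppose that $W\in\Pi_f^K$ is $H$-cuspidal at $w$.
\begin{enumerate}
\item The form $\omega_W$ defines a class $\langle W\rangle\in\rH^{b_N}(X^+,\partial;V)_\fm$. It is the unique lift of $[W]$ to this space.
\item Let $g\in\GL_N(\dA_f)$ have $g_w=1$, and let $K_H\subseteq H(\dA_f)\cap gKg^{-1}$ be an open subgroup. The map
\[
Y=H(E)\backslash H(\dA)/\mathrm U(n)^dK_H\to X,\qquad h\mapsto\diag(h,1)g,
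\]
induces $\rH^*(X^+,\partial)\to\rH_c^*(Y)$ for any local system. The pullback of $\omega_W$ is rapidly decreasing and represents the image of $\langle W\rangle$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $(Q,g)$ be good. For every maximal $Q'\supseteq Q$, the constant terms along $Q'$ of the coefficients of $\omega_W$, and of their derivatives, vanish on $\GL_N(E_\infty)g$. Indeed, they factor through the Jacquet module at $w$. On a Siegel set, an automorphic form differs from its constant term along $Q'$ by a function that decreases rapidly in the corresponding simple root, with fixed polynomial growth in the others \cite[I.2.10]{MW}. Thus $\omega_W$ extends to $X^+$ and vanishes to infinite order along $\partial$. Such forms give a fine resolution of the extension by zero of $V$, as do the forms vanishing near $\partial$ \cite[\S5]{Bor}. This defines $\langle W\rangle$, compatibly with Hecke operators.

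The closure in $X^+$ of a good face is a manifold with corners, homotopy equivalent to that face. Covering $\partial$ by such closures gives a spectral sequence from the cohomology of the good faces to that of $\partial$. By Lemma~\ref{le:bottom}(2), $\rH^{b_N-1}(\partial,V)_\fm=0$. This gives uniqueness.

For (2), cover $Y$ by finitely many Siegel sets, with torus coordinates $a=(a_1,\dots,a_n)$. Subdivide them according to an index $0\leq k\leq n$ with $a_k\geq1\geq a_{k+1}$, omitting an inequality if its index is out of range. Each piece maps into a Siegel set of $\GL_{n+1}$ for the flag given by
\[
e_1,\dots,e_k,e_{n+1},e_{k+1},\dots,e_n.
\]
Every member of this flag has special stabilizer. So the closure of the image of $Y$ in $\overline X$ is a compact subset of $X^+$. Moreover, the largest simple root of the flag is at least a constant times a positive power of $\max_ia_i^{\pm1}$. Hence $Y\to X$ is proper, and we get the map on cohomology. For the same reason, forms vanishing to infinite order along $\partial$ pull back to rapidly decreasing forms. Finally, write $\omega_W=\omega'+d\beta$, where $\omega'$ vanishes near $\partial$ and $\beta$ vanishes to infinite order along it. Pulling back proves the last assertion.
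\end{proof}

\section{Full $p$-adic $L$-function for consecutive ranks}

Let $(\Pi_n,\Pi_{n+1})$ be interlacing. Twisting its members by a Hecke character and its inverse does not change \eqref{eq:L}. So we may assume that both satisfy the parity condition of the previous section. Let $V=V_n\otimes V_{n+1}$, with lowest weight vector $v^-$.

Call a type $k$ \emph{allowed} if $k_\tau+k_{\bar\tau}$ is constant, equal to $0$ or $1$, and if adding $k_\tau$ to the exponents of $\Pi_n$ changes no $J_\tau$. The classical branching law then gives a nonzero functional $\lambda_k$ on $V$, defined over $\overline\dQ$, with
\[
\lambda_k(hv)=\prod_\tau\det(h_\tau)^{k_\tau}\lambda_k(v)\qquad\text{for }h\in\textstyle\prod_\tau H(\dC).
\]
Since $Hz^{-1}B^-$ is dense in $G$, we may normalize it by $\lambda_k(z^{-1}v^-)=1$.

Let $W=\otimes_vW_v$ be a finite Whittaker vector of the pair, with $W_w$ as in Lemma~\ref{le:smooth}. It gives a form $\omega_W$ on $Y$ of degree $b_n+b_{n+1}=\dim Y$, for suitable $K_H$. By Proposition~\ref{pr:lift}, this form is rapidly decreasing and represents a finite sum of cup products of classes $[W_n]$ and $\langle W_{n+1}\rangle$. For $\chi$ of allowed type $k$ and trivial on $\det K_H$, we claim that
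\begin{equation}\label{eq:symbol}
\int_Y\chi(\det h_f)\lambda_k(\omega_W)=\frac{c_k}{\vol(K_H)}\,L^S(\half,(\Pi_n\otimes\chi)\times\Pi_{n+1})\prod_{v\in S}Z_v(W_v,\chi).
\end{equation}
Here $S$ is a large finite set of finite places, and $c_k\neq0$ depends only on $k$ and the exponents.

Indeed, the mirabolic subgroup of $\GL_{n+1}$ preserves $E^n$. So the $H(\dA)$-translates of our Eisenstein series on $\GL_{n+1}$ restrict to cuspidal functions on it, and have the Fourier expansion of Piatetski-Shapiro and Shalika. After inserting $|\det h|^s$, the integral is entire in $s$ and unfolds in the usual way for $\operatorname{Re}s\gg0$. Setting $s=0$ gives \eqref{eq:symbol}. The constant $c_k$ is the value, on the fixed generators, of the pairing induced by $\lambda_k$ and the archimedean zeta integral. That this pairing is nonzero is Sun's theorem \cite{Sun}.

We next record the action of $\sigma\in\Aut(\dC)$. Assume that $\sigma$ fixes $\overline\dQ$, or that $\Pi_n,\Pi_{n+1}$ are relevant. In the first case $\sigma\Pi_{N,f}\simeq\Pi_{N,f}$ by Lemma~\ref{le:bottom}(1). In the second, $V$ is trivial and $\sigma\Pi_N$ is relevant \cite[Remark~2.2]{Liu}. Define $a_\sigma\in\widehat\dZ^\times$ by $\sigma\psi(x)=\psi(a_\sigma x)$ on $\dA_f$, and put
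\[
W^\sigma(g)=\sigma W(\diag(a_\sigma^{1-N},\dots,a_\sigma^{-1},1)g).
\]
This is a $\sigma$-linear isomorphism between the Whittaker models of $\Pi_{N,f}$ and $\sigma\Pi_{N,f}$. By Lemma~\ref{le:bottom}(1) and Schur's lemma,
\[
\sigma[W]=c_\sigma(\Pi_N)[W^\sigma]
\]
for a constant $c_\sigma(\Pi_N)\in\dC^\times$. Write $L(\Pi,\Xi)=L(\half,(\Pi_n\otimes\Xi)\times\Pi_{n+1})$, and let $\omega_n$ be the central character of $\Pi_n$.

\begin{lem}\label{le:galois}
For $\sigma$ as above and $\Xi\in\cG_\tP^*$, we have
\[
\sigma L(\Pi,\Xi)=\frac{c_0}{\sigma c_0}\,c_\sigma(\Pi_n)c_\sigma(\Pi_{n+1})\cdot\sigma\bigl((\omega_n\Xi^{n(n+1)/2})(a_\sigma)\bigr)\,L(\sigma\Pi,\sigma\Xi).
\]
\end{lem}

\begin{proof}
Choose $W$ so that all the $Z_v$ in \eqref{eq:symbol} are nonzero. By the uniqueness in Proposition~\ref{pr:lift}(1), we have $\sigma\langle W_{n+1}\rangle=c_\sigma(\Pi_{n+1})\langle W_{n+1}^\sigma\rangle$. So $\sigma$ carries the left side of \eqref{eq:symbol} to $c_\sigma(\Pi_n)c_\sigma(\Pi_{n+1})$ times the same integral for $(W^\sigma,\sigma\Xi)$.

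A local zeta integral is a rational function of $q^{-s}$ whose Laurent coefficients are finite sums. A change of variables therefore gives
\[
\prod_{v\in S}Z_v(W_v^\sigma,\sigma\Xi)=\sigma\Bigl((\omega_n\Xi^{n(n+1)/2})(a_\sigma)\prod_{v\in S}Z_v(W_v,\Xi)\Bigr).
\]
The local $L$-factors are equivariant \cite[Lemma~2.5]{Liu}, and the lemma follows.
\end{proof}

\begin{theorem}\label{th:measure}
Let $(\Pi_n,\Pi_{n+1})$ be interlacing and $\tP$-ordinary.
\begin{enumerate}
\item The function $\cL(\Pi_n,\Pi_{n+1})$ on $\cG_\tP^*$ is an algebraic measure $\mu$.
\item Suppose that $\tP$ contains all $p$-adic places. If $\chi$ is unramified outside $p$, has allowed type $k$, and satisfies $D_w(\chi)\neq0$ for some auxiliary $w$, then
\[
\int_{\cG_\tP}\widehat\chi\,d\mu=C_k\,\cL(\Pi_n,\Pi_{n+1})(\chi).
\]
The constant $C_k\neq0$ depends only on $k$ and the exponents.
\end{enumerate}
\end{theorem}

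\begin{proof}
Fix an auxiliary $w$. Take $W_\tP=W_{f_0}$ and $W_w$ as in Lemma~\ref{le:smooth}. At the other finite places take vectors whose zeta integrals are the $L$-factors. Let $K=K^\tP K_0\subseteq G(\widehat O_E)$ fix $W$, with $K^\tP$ neat. Let $Y_c$ be the space $Y$ of level $(K^\tP\cap H)H_c$, and let $I_c(\chi)$ be the integral \eqref{eq:symbol} over $Y_c$ for the vector $\alpha^{-c}g_cW$. By \eqref{eq:llss} and Lemma~\ref{le:cell}, the factor $\vol(H_c)$ cancels. So for $\chi$ unramified outside $\tP$ and large $c$,
\begin{equation}\label{eq:value}
I_c(\chi)=c'c_k\,\chi_\tP(-1)^mD_w(\chi)\,\cL(\Pi_n,\Pi_{n+1})(\chi),
\end{equation}
with $c'\neq0$ independent of $c$ and $\chi$.

The group $G(E\otimes\dQ_p)$ acts on $V$ through the embeddings $\tau$. Choose an $O_{\dC_p}$-lattice $V^\circ=V_n^\circ\otimes V_{n+1}^\circ$ that is stable under $G(O_E\otimes\dZ_p)$ and is the sum of its weight spaces. It defines integral local systems, with fiber $g_pV^\circ$ at $g$. After scaling the lattices, the finitely many classes $[W_n]$ and $\langle W_{n+1}\rangle$ that make up $W$ come from integral classes of level $K$. This scaling does not depend on $c$.

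Pull these classes back along $h\mapsto hg_c$, take their cup products, and integrate over a connected component $x$ of $Y_c$, represented by $h_x\in H(\dA_f)$. The result lies in the coinvariants of the fundamental group, and is represented by $h_{x,p}g_cv_x$ for some $v_x\in V^\circ$. Therefore
\begin{equation}\label{eq:sum}
I_c(\chi)=\sum_x\widehat\chi(\det h_x)\,\lambda_k(z^{-1}\alpha^{-c}t^cv_x).
\end{equation}
By Definition~\ref{de:ordinary}, $\alpha$ has the same $p$-adic absolute value as the eigenvalue of $t$ on $v^-$. Positive roots take integral values on $t$, so $\alpha^{-1}t$ preserves $V^\circ$. Hence the finitely supported measures
\[
\mu_c=\sum_x\lambda_0(z^{-1}\alpha^{-c}t^cv_x)\,[\det h_x]
\]
on $\cG_\tP$ are uniformly bounded. By \eqref{eq:value}, their values at each finite character are eventually constant. So they converge to a measure on every continuous function. Thus $D_w\cdot\cL(\Pi_n,\Pi_{n+1})$ is a measure, and Lemma~\ref{le:euler} removes $D_w$.

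The local factors of $\Pi_n,\Pi_{n+1}$ are defined over $\overline\dQ$, so the $\gamma$-factors and local $L$-factors in \eqref{eq:L} are algebraic numbers. By Lemma~\ref{le:galois}, the ratios of the nonzero values $L(\Pi,\Xi)$ are fixed by $\Aut(\dC/\overline\dQ)$. This proves (1).

In (2), every positive root at every $\tau$ takes a value divisible by $p$ on $t$. So $\alpha^{-c}t^cv_x$ is congruent modulo $p^cV^\circ$ to a multiple of $v^-$. As $\lambda_k$ and $\lambda_0$ agree on $z^{-1}v^-$, formula \eqref{eq:sum} shows that $I_c(\chi)-\int\widehat\chi\,d\mu_c$ tends to $0$. Now \eqref{eq:value} gives (2), with $C_k=(-1)^{m\sum_\tau k_\tau}c_k/c_0$.
\end{proof}

For cuspidal summands $\pi$ of $\Pi_n$ and $\pi'$ of $\Pi_{n+1}$, let $\cL_{\pi,\pi'}$ be the factor of \eqref{eq:L} formed from $L^\tP(\half,(\pi\otimes\chi)\times\pi')$ and the characters $\nu_i,\nu'_j$ belonging to $\pi_u,\pi'_u$.

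\begin{corollary}\label{co:factor}
Let $\cG$ be a quotient of $\cG_\tP$ on which the image of $\mu$ is not a zero divisor. Then every $\cL_{\pi,\pi'}$ is an algebraic measure on $\cG$, and the image of $\mu$ is their product.
\end{corollary}

\begin{proof}
All the $\cL_{\pi,\pi'}$ are generically nonzero on $\cG^*$. Twisting only $\pi$ and $\pi'$ by $\theta,\theta'\in\cG^*$ gives another interlacing $\tP$-ordinary pair. Apply Theorem~\ref{th:measure}(1) and Lemma~\ref{le:four}.
\end{proof}

\section{The period}

In this section all representations are relevant.

\begin{proposition}\label{pr:asai}
For $\sigma\in\Aut(\dC)$, the number
\[
c_\sigma(\Pi)\cdot\frac{L(1,\sigma\Pi,\As^{(-1)^N})}{\sigma L(1,\Pi,\As^{(-1)^N})}
\]
is the same for all relevant $\Pi$ of rank $N$.
\end{proposition}

\begin{proof}
Changing $\psi$ translates Whittaker functions by a rational diagonal matrix, so we may take $\psi$ trivial on $\dA_F$. Let $P_N$ be the mirabolic subgroup. For a place $v$ of $F$ and Whittaker vectors $W$ of $\Pi_v$ and $W'$ of $\Pi_v^\vee$, put
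\[
(W,W')_v=\int_{U_N(E_v)\backslash P_N(E_v)}WW',\qquad
\ell_v(W')=\int_{U_N(F_v)\backslash P_N(F_v)}W'\cdot\eta^{N-1}\circ\det.
\]
These integrals converge, and they are nonzero functionals by the theory of the Kirillov model.

We use two formulas from \cite[\S1.3, Chapter~6 and \S8.1]{BPCZ}. Let $\varphi$ be a Schwartz function on $\dR_{>0}\GL_N(E)\backslash\GL_N(\dA)$ supported on the cuspidal datum of $\Pi^\vee$. Define $\varphi_0\in\Pi^\vee$ by requiring its Petersson pairing with each $f\in\Pi$ to be $\int E(f)\varphi$. Let $W,W'$ be the Whittaker functions of $E(f),E(\varphi_0)$. Then, for a large finite set $S$ of finite places,
\begin{align*}
\int E(f)\varphi&=C_S\,L^{S,*}(1,\Pi\times\Pi^\vee)\,(W,W')_{S\cup\infty},\\
\int_{\dR_{>0}\GL_N(F)\backslash\GL_N(\dA_F)}\varphi\cdot\eta^{N-1}\circ\det&=2^{-d(\Pi)}C'_S\,L^{S,*}(1,\Pi,\As^{(-1)^{N-1}})\,\ell_{S\cup\infty}(W').
\end{align*}
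The star denotes the leading coefficient. The nonzero constants $C_S,C'_S$ do not depend on $\Pi$, and change by rational factors with $S$.

Put $e=\dim X-b_N=dN(N+1)/2-1$. For small $K$, the oriented manifold
\[
X'=\GL_N(F)\backslash\GL_N(\dA_F)/\dR_{>0}\mathrm{SO}(N)^d\bigl(K\cap\GL_N(\dA_{F,f})\bigr)
\]
has dimension $e$ and maps properly to $X$. Weighted by $\eta^{N-1}\circ\det$, it has a Poincar\'e dual class in $\rH^{b_N}(X,\dQ)$. By Lemma~\ref{le:bottom}(1), the $\fm$-component of this class is $[W_\Pi]$ for a unique $W_\Pi$. As the class is rational,
\begin{equation}\label{eq:dual}
c_\sigma(\Pi)\,W_\Pi^\sigma=W_{\sigma\Pi}.
\end{equation}

To compute $W_\Pi$, let $\beta$ be a closed compactly supported $e$-form that is orthogonal to the other generalized eigenspaces of $\rH^{b_N}(X,\dC)$. Its projection to the cuspidal datum of $\Pi^\vee$ is closed and rapidly decreasing \cite[Chapter~2]{BPCZ}. The projection pairs with every automorphic cohomology class as $\beta$ does, so it has the same class. Applying $\varphi\mapsto\varphi_0$ to its coefficients gives a $(\mathfrak g,K_\infty)$-cochain of degree $e$ with values in $\Pi^\vee$. The space of such cochains for $\Pi_\infty^\vee$ is a line, since the differentials vanish \cite[II.3.1, III.3.3]{BW}. So our cochain is a fixed generator $\omega^e$ tensored with some $W'\in(\Pi_f^\vee)^K$. Every $W'$ occurs, by Poincar\'e duality.

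Now apply the two formulas to $\int_X[W_\Pi]\wedge\beta=\int_{X'}\eta^{N-1}\beta$, and use $L(s,\Pi\times\Pi^\vee)=L(s,\Pi,\As^+)L(s,\Pi,\As^-)$. We obtain
\begin{equation}\label{eq:wpi}
(W_\Pi,W')_S=r\cdot A_N\cdot L^S(1,\Pi,\As^{(-1)^N})^{-1}\,\ell_S(W').
\end{equation}
Here $r\in\dQ^\times$ depends only on $K$, $S$ and $d(\Pi)$. The constant $A_N$ is independent of these data and of $\Pi$. It is a nonzero multiple of $\ell_\infty(\omega^e(x))$, where $x$ spans the top exterior power of the tangent space of $X'$.

We check that $A_N\neq0$, one archimedean place at a time. There $\Pi_v^\vee$ is induced from the characters $(z/|z|)^{2\rho_i}$. By multiplicity one for $(\GL_N(\dC),\GL_N(\dR))$ \cite{AG}, the functional $\ell_v$ is a nonzero multiple of
\[
f\mapsto\int_{\mathrm O(N)}f(k)\det(k)^{N-1}\,dk.
\]
Let $x_v$ and $y_v$ span the top exterior powers of the symmetric and of the upper triangular matrices in $\mathfrak{sl}_N(\dC)$. As $y_v$ has weight $2\rho$, the generator $\omega^e$ is the product of a volume form on the central directions with the maps $x\mapsto(k\mapsto\langle kx,y_v\rangle)$, for the invariant hermitian product. The group $\mathrm O(N)$ acts on $x_v$ by $\det^{N+1}$, so the integral equals $\langle x_v,y_v\rangle$. This is nonzero, because upper triangular matrices project isomorphically onto symmetric ones.

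Finally, as in Lemma~\ref{le:galois}, we have $(W^\sigma,W'^\sigma)_S=\sigma(W,W')_S$ and $\ell_S(W'^\sigma)=\pm\sigma\ell_S(W')$, with a sign depending only on $\sigma$ and $N$. Take $K$ so small that $\ell_S(W')\neq0$ for some $W'$. By \eqref{eq:dual}, \eqref{eq:wpi} and \cite[Lemma~2.5]{Liu}, the number in the proposition is $\pm A_N/\sigma A_N$.
\end{proof}

\begin{proposition}\label{pr:rational}
For $\Pi=\Pi_n\boxtimes\Pi_{n+1}$ relevant, $\Xi\in\cG_\tP^*$ and $\sigma\in\Aut(\dC)$, we have
\[
\sigma\left(\frac{L(\Pi,\Xi)}{\Omega(\Pi)}\right)=\sigma\Xi(a_\sigma)^{n(n+1)/2}\,\frac{L(\sigma\Pi,\sigma\Xi)}{\Omega(\sigma\Pi)}.
\]
\end{proposition}

\begin{proof}
The character $\omega_n$ is conjugate self-dual and trivial at infinity, hence trivial on $\dA_F^\times$. By Lemma~\ref{le:galois} and Proposition~\ref{pr:asai}, the identity holds up to a factor that depends only on $\sigma$, $n$ and $E$. For $\Xi=1$ and root number $+1$ it holds exactly, by \cite[Theorem~5.2]{Liu} with $\tP=\emptyset$. So it suffices to find one relevant $\Pi$ with $L(\Pi,1)\neq0$.

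We follow \cite[Theorem~1.2]{Zha}. Take totally definite unitary groups $\mathrm U_n\subseteq\mathrm U_{n+1}$ and a split place $v$. Choose an automorphic representation $\pi_{n+1}$ that is trivial at infinity and supercuspidal at $v$. By the Kirillov model, it has a nonzero vector lying in a supercuspidal Bernstein component for $\GL_n(F_v)$. By weak approximation, a translate of this vector away from $v$ has nonzero restriction to $\mathrm U_n(\dA_F)$. So it has nonzero period against some $\pi_n$ that is trivial at infinity and supercuspidal at $v$. The base changes of $\pi_n,\pi_{n+1}$ are cuspidal and relevant \cite{KMSW}. Their central value is nonzero, by the Gan--Gross--Prasad conjecture \cite{BPCZ}.
\end{proof}

Let $\dL$ be a finite extension of $\dQ_p$. A relevant $\dL$-representation is \emph{semi-stably ordinary} at $u$ if it is ordinary at $u$ and the characters $\mu_i=\nu_i|\cdot|^{(1-N)/2}$ are unramified and $\dL$-valued. For $\iota\colon\dL\to\dC$, we form \eqref{eq:L} for $\iota\Pi$ from the characters $\iota\mu_i$.

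\begin{theorem}\label{th:main}
Let $\Pi_n,\Pi_{n+1}$ be relevant $\dL$-representations that are semi-stably ordinary at every $u\mid\tP$. There is a unique bounded $\dL$-valued measure $\sL_\tP(\Pi)$ on $\cG_\tP$ such that
\[
\iota\sL_\tP(\Pi)(\Xi)=\frac{\cL(\iota\Pi_n,\iota\Pi_{n+1})(\iota\Xi)}{\Omega(\iota\Pi)}
\]
for every finite character $\Xi\colon\cG_\tP\to\overline\dL^\times$ and every embedding $\iota\colon\overline\dL\to\dC$.
\end{theorem}

\begin{proof}
For our fixed identification $\dC_p=\dC$, Theorem~\ref{th:measure} gives a unique bounded measure with these values. The characters $\nu_i\nu'_j|\cdot|^{1/2}=\mu_i\mu'_j|\cdot|^n$ are unramified. Hence $\sigma$ carries the product of the inverse $\gamma$-factors in \eqref{eq:L} to $\sigma\Xi(a_\sigma)^{-n(n+1)/2}$ times the product for $(\sigma\Pi,\sigma\Xi)$. By Proposition~\ref{pr:rational}, the right side of the formula is therefore $\Aut(\dC)$-equivariant. Now $\Pi$ and the $\mu_i,\mu'_j$ are defined over a number field contained in $\dL$. By Fourier inversion, the measure takes values in that field. Equivariance then gives the formula for every $\iota$.
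\end{proof}

\begin{remark}
Suppose that $\Xi$ has conductor exponent $c_u\geq1$ at every $u\mid\tP$. Then the Euler factors above $\tP$ are trivial. With the unit $\omega(\Pi_u)$ of \cite[Notation~4.9]{Liu}, we have
\[
\prod_{i+j\leq n+1}\nu_i\nu'_j(\varpi_u)=\omega(\Pi_u)\,q_u^{-n(n+1)(2n+1)/12}.
\]
Normalize the Gauss sum as $G(\Xi)=\prod_{u\mid\tP}q_u^{c_u}\varepsilon(0,\Xi_u)^{-1}$. Up to a constant in $\dL^\times$ coming from the conductor of $\psi$, the factor above $\tP$ in Theorem~\ref{th:main} is
\[
G(\Xi)^{n(n+1)/2}\prod_{u\mid\tP}\left(\frac{q_u^{(n-1)n(n+1)/6}}{\omega(\Pi_u)}\right)^{c_u}.
\]
This is \cite[Hypothesis~7.14]{Liu}. If $\tP$ consists of split places and $\Xi$ is anticyclotomic as in \cite{Liu}, then $G(\Xi)$ is a constant times $\prod_{v\in\tP}q_v^{c_v}$. The factor becomes $\prod_v(q_v^{n(n+1)(2n+1)/6}/\omega(\Pi_v))^{c_v}$, which is the one in \cite[Theorem~5.2]{Liu}.
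\end{remark}

\section{Full $p$-adic $L$-function for arbitrary ranks}

From now on $\tP$ consists of all $p$-adic places of $F$, and we say ``ordinary'' for ``$\tP$-ordinary''. For a pair $(\Pi,\Pi')$ of ranks $(N,N')$ we consider the following condition.
\begin{itemize}
\item[($\dagger$)] If $N,N'$ are both even and at least two $p$-adic places of $F$ are nonsplit in $E$, then at every $\tau$ above such a place the two middle exponents of $\Pi$ differ by at least $4$, and so do those of $\Pi'$.
\end{itemize}
For a CM type $\Phi$ of $E$, call the pair \emph{$\Phi$-wide} if $a_{\tau,i}+a'_{\tau,j}\neq-\half$ for all $\tau\in\Phi$ and all $i,j$. Fix an imaginary quadratic field $E_0\not\subseteq E$ in which $p$ splits, and put $E'=EE_0$.

\begin{lem}\label{le:complete}
Let $(\Pi,\Pi')$ be ordinary of regular weight and satisfy $(\dagger)$, and let $\Phi$ be a CM type. There are isobaric sums $\Sigma,\Sigma'$, possibly empty, of Hecke characters of $E$ and automorphic inductions of Hecke characters of $E'$, such that:
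\begin{enumerate}
\item $(\Pi\boxplus\Sigma,\Pi'\boxplus\Sigma')$ is ordinary and interlacing;
\item $(\Pi,\Sigma')$, $(\Sigma,\Pi')$ and $(\Sigma,\Sigma')$ are ordinary, of regular weight, and $\Phi$-wide.
\end{enumerate}
If $N'=1$, we may take $\Sigma$ empty.
\end{lem}

\begin{proof}
For each $\tau$, color the points $a_{\tau,i}$ red and the points $-a'_{\tau,j}$ blue. The sequence of colors encodes $J_\tau$, so it depends only on the place $u$ induced by $\tau$. The configuration at $\bar\tau$ is the negative of that at $\tau$. Interlacing means that the colors alternate and that both ends are blue. Being $\Phi$-wide means that, for $\tau\in\Phi$, no blue point is $\half$ above a red one.

We add points for $\tau\in\Phi$, and their negatives for $\bar\tau$. Between adjacent red points $x<x'$, add the blue point $x'-\half$. Between adjacent blue points $y<y'$, add the red point $y+\half$. Beyond each red end, add a distant blue point. The colors now alternate. The sequence of colors, together with the labels ``old'' and ``new'', depends only on $u$. Let $n_u$ be the number of red points.

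We make all the $n_u$ equal by adding distant points at the ends. If $u\neq\bar u$, adding two points at the top for $u$ and at the bottom for $\bar u$ raises $n_u=n_{\bar u}$ by $1$. If $u=\bar u$, adding two points at each end raises $n_u$ by $2$. So we only need the $n_u$ with $u=\bar u$ to have the same parity. For such $u$ the sequence is a palindrome, and $n_u$ is odd exactly when the middle point is red. If $N+N'$ is odd, this point belongs to the member of odd rank, whatever $u$ is. Otherwise $N,N'$ are both even, and the two middle old points have the same color. By $(\dagger)$ we may then change the parity by inserting three points between them instead of one:
\[
x'-\tfrac52,\ x'-2,\ x'-\half\qquad\text{or}\qquad y+\half,\ y+2,\ y+\tfrac52.
\]

For $\tau\in\Phi$, a red point and the next blue point are now at distance at least $\frac32$ whenever one of them is new. This gives wideness in (2). It also shows that new points of the same color are at distance at least $2$. If $N'=1$, no red point has been added.

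It remains to realize exponents $(b_{\tau,i})_{1\leq i\leq M}$ with $b_{\bar\tau,i}=-b_{\tau,M+1-i}$ by an ordinary representation. Fix an embedding $\varsigma$ of $E_0$. For $i\leq M/2$, take a unitary Hecke character of $E'$ with exponent $b_{\tau,i}$ at $(\tau,\varsigma)$, hence $b_{\tau,M+1-i}$ at $(\tau,\bar\varsigma)$, and induce it to $E$. If $M$ is odd, add a Hecke character of $E$ for the middle exponents. Each $u\mid p$ splits in $E'$ into two places, corresponding to $\varsigma$ and $\bar\varsigma$. So the isobaric sum is ordinary. The pairs in (1) and (2) are ordinary because the labelled sequences depend only on $u$.
\end{proof}

\begin{lem}\label{le:wide}
If $(\Pi,\Pi')$ is ordinary, of regular weight, and $\Phi$-wide, then $\cL(\Pi,\Pi')$ is generically nonzero.
\end{lem}

\begin{proof}
Base change to $E'$ \cite{AC} preserves the hypotheses, for the induced CM type $\Phi'$, and there $(\dagger)$ is vacuous. Complete the base change by Lemma~\ref{le:complete}. The completed pair is $\Phi'$-wide. Let $\mu$ be the pushforward to $\cG_\tP$ of its measure. As a function on $\cG_\tP^*$, it has $\cL(\Pi,\Pi')$ as a factor. So it suffices to show that $\mu$ is not a zero divisor.

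Let $\kappa$ be a Hecke character of $E$, unramified outside $p$, whose type is the characteristic function of $\Phi$. For $\Xi\in\cG_\tP^*$, put $\chi=(\kappa\Xi\xi)\circ\Nm_{E'/E}$, where $\xi$ is a character of large order of the cyclotomic $\dZ_p$-extension. By wideness, $\chi$ has allowed type. We have $D_w(\chi)\neq0$ for a fixed $w$, since the Frobenius of $w$ has infinite order in that extension. The $\gamma$-factors in \eqref{eq:L} are $\varepsilon$-factors, since $\xi$ is highly ramified above $p$. The $L$-value is a product of Rankin--Selberg values at $s=1$ of unitary cuspidal representations, so it is nonzero \cite{Sha}. By Theorem~\ref{th:measure}(2), $\int\widehat\kappa\,\Xi\,\xi\,d\mu\neq0$. As $\Xi$ is arbitrary, $\mu$ is nonzero in every factor of $\Lambda(\cG_\tP)$.
\end{proof}

\begin{theorem}\label{th:ranks}
Let $(\Pi,\Pi')$ be an ordinary pair of arbitrary ranks and regular weight, satisfying $(\dagger)$.
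\begin{enumerate}
\item There are $\Omega\in\dC^\times$ and a bounded $\overline\dQ$-valued measure $\sL$ on $\cG_\tP$ such that, for every finite character $\Xi$,
\[
\int_{\cG_\tP}\Xi\,d\sL=\prod_{u\mid p}\prod_{(i,j)\in J_u}\gamma(\half,\nu_i\nu'_j\Xi_u)^{-1}\cdot\frac{L^\tP(\half,(\Pi\otimes\Xi)\times\Pi')}{\Omega}.
\]
\item Let $k$ be a type with $k_{\bar\tau}=-k_\tau$, such that adding $k$ to the exponents of $\Pi$ changes no $J_\tau$. There is $\Omega_k\in\dC^\times$ such that
\[
\int_{\cG_\tP}\widehat\chi\,d\sL=\Omega_k^{-1}\cL(\Pi,\Pi')(\chi)
\]
for every Hecke character $\chi$ of type $k$ unramified outside $p$.
\end{enumerate}
\end{theorem}

\begin{proof}
Take $\Sigma,\Sigma'$ from Lemma~\ref{le:complete}, and put
\[
f=\cL(\Pi,\Pi'),\quad A=\cL(\Pi,\Sigma'),\quad B=\cL(\Sigma,\Pi'),\quad C=\cL(\Sigma,\Sigma').
\]
By Lemma~\ref{le:wide}, the functions $A,B,C$ are generically nonzero. For $\theta,\theta'\in\cG_\tP^*$,
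\begin{equation}\label{eq:product}
f^{\theta\theta'}A^\theta B^{\theta'}C=\cL\bigl((\Pi\otimes\theta)\boxplus\Sigma,\ (\Pi'\otimes\theta')\boxplus\Sigma'\bigr)
\end{equation}
is an algebraic measure, by Theorem~\ref{th:measure}(1). Lemma~\ref{le:four} gives (1).

The types in (2) form a product of intervals. Moving one step at a time, we may assume that $k_{\tau_0}=1$, $k_{\bar\tau_0}=-1$, and $k_\tau=0$ otherwise. Fix $\kappa$ of this type, unramified outside $p$. Write $f_\kappa(\Xi)=\cL(\Pi,\Pi')(\kappa\Xi)$ and $\widehat f(\Xi)=\int\widehat\kappa\,\Xi\,df$, and similarly for $A,B,C$. We must show that $\widehat f$ is a nonzero multiple of $f_\kappa$.

Each of $A,B,C$ is a product of functions attached to pairs over $E$ or $E'$ in which one member has rank one. So they are measures, by (1). Choose $\Phi$ to contain $\tau_0$. Then $k$ is allowed for the completed pair. After twisting by $\kappa$, the three auxiliary pairs are wide for the CM type obtained from $\Phi$ by replacing $\tau_0$ with $\bar\tau_0$. Hence $A_\kappa,B_\kappa,C_\kappa$ are generically nonzero. As $\kappa$ is unitary, $D_w(\kappa\Xi)$ never vanishes. So Theorem~\ref{th:measure}(2), applied to \eqref{eq:product}, gives
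\begin{equation}\label{eq:twist}
\widehat f^{\,\theta\theta'}\widehat A^{\,\theta}\widehat B^{\,\theta'}\widehat C=C_k\cdot f_\kappa^{\theta\theta'}A_\kappa^\theta B_\kappa^{\theta'}C_\kappa,
\end{equation}
where the constant $C_k$ is independent of $\theta,\theta'$.

Suppose first that $N'=1$, so that $B=C=1$. Take $\theta=1$, evaluate \eqref{eq:twist} at a character where $\widehat A\,A_\kappa\neq0$, and let $\theta'$ vary. This proves (2) for $N'=1$ over any CM field, and by symmetry for $N=1$.

In general, it follows that $\widehat A,\widehat B,\widehat C$ are nonzero multiples of $A_\kappa,B_\kappa,C_\kappa$. Given $\Xi$, choose $\theta'$ with $A_\kappa(\Xi/\theta')\neq0$, and then $\theta$ with $B_\kappa(\Xi/\theta)\,C_\kappa(\Xi/\theta\theta')\neq0$. Evaluating \eqref{eq:twist} at $\Xi/\theta\theta'$ and cancelling the auxiliary factors proves (2).
\end{proof}

\end{document}
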